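\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cD}{\mathcal D}

\title{Complete Scalar-Flat K\"ahler Metrics\\ on Complements of Divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the complement of a smooth ample curve in a projective surface carries a complete scalar-flat K\"ahler metric if and only if the genus of the curve is at most one. Nothing is assumed about the metric at infinity. The existence part is completed by new metrics on affine $\C$-bundles over elliptic curves. The obstruction holds in all dimensions: a complete K\"ahler metric cannot have non-negative scalar curvature near a canonically polarized divisor at infinity, nor near a deleted isolated $\mathbb Q$-Gorenstein singularity which is not log terminal. It follows from a finite volume theorem for metrics whose scalar curvature has integrable negative part. We also prove a Cohn-Vossen inequality for the total scalar curvature.
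\end{abstract}

\section{Introduction}

Given a divisor $D$ in a compact K\"ahler manifold $M$, one would like to know whether $M\backslash D$ carries a complete K\"ahler metric with vanishing Ricci curvature, or at least with vanishing scalar curvature. Tian--Yau~\cite{TY} found a complete Ricci-flat K\"ahler metric when $D$ is a smooth anticanonical divisor of a Fano manifold, and the asymptotically locally Euclidean (ALE) spaces of Kronheimer~\cite{Kr} give further examples. Scalar-flat K\"ahler (SFK) metrics exist on many more manifolds, since the first Chern class need not vanish. LeBrun~\cite{LB} constructed ALE SFK metrics on the negative line bundles over $\CP^1$, and Honda~\cite{Hon} deformed them, by twistor methods, to all affine $\C$-bundles of negative degree over $\CP^1$. These are the complements of positive sections in Hirzebruch surfaces. The ALE theory has since gone much further; see Han--Viaclovsky~\cite{HV} for existence and Yao~\cite{Yao} for uniqueness. Hwang--Singer~\cite{HS} produced complete SFK metrics on other line bundles, and Aoi~\cite{Aoi} studied complements of ample divisors of constant positive scalar curvature.

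Less is known about necessary conditions. On a compact manifold there is Yau's theorem~\cite{Y74} that positive total scalar curvature forces the plurigenera to vanish. At infinity, the ordinary differential equation of~\cite{HS} excludes a negatively curved divisor for metrics of a special circle-invariant form, and an inequality of Auvray~\cite{Au} excludes it for metrics of Poincar\'e type. Such results do not tell us which manifolds have no complete SFK metric at all, because a complete metric need not be asymptotic to any model.

In this article we obtain necessary conditions \emph{from completeness alone}, and use them to settle the existence problem for complements of smooth ample curves.

\begin{Theorem}\label{thm:main}
Let $C$ be a smooth ample curve in a smooth projective surface $M$. Then $M\backslash C$ admits a complete SFK metric if and only if the genus of $C$ is at most one.
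\end{Theorem}

In genus zero the metrics are the flat one, a quotient of the Eguchi--Hanson metric, and those of Honda. In genus one there are the Tian--Yau spaces and one further family, the affine $\C$-bundles of negative degree over elliptic curves. Here, as in~\cite{Hon}, the degree of an affine bundle is that of its linear part. These surfaces have no Ricci-flat K\"ahler metric. In Theorem~\ref{thm:ell} we construct complete SFK metrics on all of them, with quadratic volume growth and square-integrable curvature. In fact we can treat every degree.

\begin{Theorem}\label{thm:affine}
An affine $\C$-bundle over a compact Riemann surface of genus $g\ge1$ admits a complete SFK metric if and only if $g=1$ and its degree is non-positive.
\end{Theorem}

Together with~\cite{Hon}, this decides the question for all affine $\C$-bundles over compact Riemann surfaces, apart from the line bundles of non-negative degree over $\CP^1$, which we leave open.

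Next we explain the obstruction. It is local at infinity and valid in all dimensions. From now on $M$ is a compact connected K\"ahler manifold of dimension $n\ge2$, and $D\ne0$ is a reduced divisor with simple normal crossings. We write $s$ for half the Riemannian scalar curvature, and $s_\pm=\max(\pm s,0)$.

\begin{Theorem}\label{thm:no}
Suppose that one of the following holds:
\begin{itemize}\itemsep=0pt
\item[$(i)$] $K_M+D$ has a Hermitian metric of positive curvature near $D$. This is the case if $D$ is smooth and $K_D$ is ample, whatever the normal bundle of $D$.
\item[$(ii)$] $D$ is the exceptional divisor of a log resolution, obtained by blow-ups, of an isolated normal $\mathbb Q$-Gorenstein singularity which is not log terminal.
\end{itemize}
Then no K\"ahler metric on a deleted neighborhood of $D$ is complete along $D$ and has $s\ge0$.
\end{Theorem}

Isolated singularities are algebraic~\cite{Ar}, so (ii) applies to every germ of this kind. It is sharp for surfaces, where log terminal singularities are quotient singularities and $\C^2\backslash\{0\}$ has a complete ${\rm U}(2)$-invariant SFK metric~\cite{FYZ}. The obstruction is not a topological one in general (Remark~\ref{rem:top}).

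Theorem~\ref{thm:no} rests on the following finiteness theorem, whose curvature hypothesis is that of Huber's theorem~\cite{Hu} on open Riemann surfaces. It concerns ends of general type (Definition~\ref{def:gt}). These include the ends in Theorem~\ref{thm:no} and the ends of all quasi-projective manifolds of log general type. We fix a K\"ahler form $\omega_M$ on $M$, and say that $\omega$ has \emph{finite mass} if $\omega_M\wedge\omega^{n-1}$ is integrable near $D$.

\begin{Theorem}\label{thm:fin}
Suppose that the end along $D$ is of general type. Let $\omega$ be a K\"ahler metric which is complete along $D$, and assume that $s_-$ is integrable near $D$. Then, near $D$, the metric has finite mass and finite volume, and $s$ is integrable.
\end{Theorem}

For $n=1$ this would be false, as the flat plane shows. Finally, if a K\"ahler metric on $M\backslash D$ has finite mass, then $\omega^{n-1}$ extends to a closed current on $M$ and has a cohomology class $[\omega^{n-1}]$. The inequality $\int K\,dA\le2\pi\chi$ of Cohn-Vossen~\cite{CV} then extends as follows, with no positivity assumption on $(M,D)$.

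\begin{Theorem}\label{thm:CV}
Let $\omega$ be a complete K\"ahler metric of finite mass on $M\backslash D$, with $s_-$ integrable. Then $s$ is integrable and
\[
\int_{M\backslash D}s\,\omega^n\le-2\pi n\;c_1(K_M+D)\cdot[\omega^{n-1}].
\]
\end{Theorem}

The last three theorems are proved by comparing $\omega^n$ with negatively curved volume forms that have poles along $D$, an idea which goes back to Carlson--Griffiths~\cite{CG}. Since no bound on the Ricci curvature is available, we use Yau's $L^2$ Liouville argument~\cite{Y76} in place of the Schwarz lemma. The main observation is that the comparison yields a \emph{proper superharmonic function} on the end, whose flux bounds the mass. Sections~\ref{s:pre} and~\ref{s:obs} contain these arguments. The new metrics and the classification are in Section~\ref{s:ell}.

\section{Preliminary computations for complete ends}\label{s:pre}

\subsection{Notation and convention}

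Write $D=\sum D_j$. Let $\sigma_j$ be a defining section of $D_j$, measured in a smooth Hermitian metric for which $|\sigma_j|<1$, and put
\[
t_j=-\log|\sigma_j|^2,\qquad t=\sum t_j.
\]
The form $\ddb t_j$ on $M\backslash D$ extends to a smooth form on $M$ in the class $2\pi c_1(D_j)$, which we denote by the same symbol.

For a large regular value $T$ of $t$ we put $W=\{T\le t<\infty\}$. Its boundary $\partial W=\{t=T\}$ is compact, and it meets every component of $W$ because $M\backslash D$ is connected. A K\"ahler metric $\omega$ on a deleted neighborhood of $D$ is \emph{complete along $D$} if the distance from $\partial W$ is a proper function on $W$. This does not depend on $T$. Throughout Sections~\ref{s:pre} and~\ref{s:obs}, $\omega$ is such a metric, and $T$ is so large that all hypotheses made near $D$ hold on a neighborhood of $W\cup D$.

For a $(1,1)$-form $\alpha$ we define $\tr\alpha$ by $(\tr\alpha)\,\omega^n=n\,\alpha\wedge\omega^{n-1}$. We put
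\[
\Delta=\tr\ddb,\qquad \rho=-\ddb\log\omega^n,\qquad s=\tr\rho .
\]
Functions are integrated against $\omega^n$, and $C$ denotes various constants.

Fix a smooth function $\kappa:M\to[0,1]$ which equals $1$ near $D$ and vanishes near $\{t\le T\}$. Then $d\kappa$ has compact support in the interior of $W$. If $h$ is locally integrable and $\kappa\Delta h$ is a finite measure, we define the \emph{flux of $h$ at infinity} by
\[
\Phi(h)=\int_W(\kappa\,\Delta h-h\,\Delta\kappa).
\]

\subsection{Subharmonic functions}

Completeness enters only through the following lemma.

\begin{Lemma}\label{lem:max}
Let $G$ be upper semi-continuous on $W$ and subharmonic in its interior. If $\int_We^G<\infty$, then $G\le\max_{\partial W}G$.
\end{Lemma}

\begin{proof}
Take $c>\max_{\partial W}G$ and put $v=(e^{G/2}-e^{c/2})_+$. This function is subharmonic and locally bounded, so its gradient is locally square-integrable. It lies in $L^2(W)$ and vanishes near $\partial W$. Let $d$ be the distance from $\partial W$. The function $\xi=\min\{1,(2-d/R)_+\}$ has compact support, and testing $\Delta v\ge0$ against $\xi^2v$ gives
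\[
\int_W\xi^2|\nabla v|^2\le4\int_Wv^2|\nabla\xi|^2\le\frac4{R^2}\int_Wv^2 .
\]
Letting $R\to\infty$, we see that $v$ is locally constant. Hence $v=0$, that is, $G\le c$.
\end{proof}

\begin{Lemma}\label{lem:pot}
Let $f\ge0$ be locally Lipschitz and integrable on $W$. Then there is a function $u\in C^2(W)$ with $u\ge0$, $\Delta u=-f$ and $\Phi(u)\le0$.
\end{Lemma}

\begin{proof}
Choose regular values $T_k\nearrow\infty$, and solve $\Delta u_k=-f$ on $W_k=\{T\le t\le T_k\}$ with zero boundary values. The $u_k$ are non-negative and increase with $k$. The Green functions $g_k$ of $W_k$ increase to the Dirichlet Green function $g$ of $W$, which exists since each component of $W$ has non-empty boundary.

Let $o$ be an interior point and $B$ a small ball around it. By the maximum principle, $g_k(o,\cdot)\le\max_{\partial B}g(o,\cdot)$ outside $B$. As $f$ is integrable and locally bounded, the sequence $u_k(o)=\int g_k(o,\cdot)f$ is bounded. Harnack's theorem and elliptic estimates now show that $u_k$ converges in $C^2_{\rm loc}(W)$ to a solution $u\ge0$.

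For large $k$, Green's formula identifies $\int_{W_k}(\kappa\Delta u_k-u_k\Delta\kappa)$ with a positive multiple of the integral of the outward normal derivative of $u_k$ over $\{t=T_k\}$. This is non-positive, and in the limit we get $\Phi(u)\le0$.
\end{proof}

\begin{Lemma}\label{lem:flux}
Let $v$ be superharmonic in the interior of $W$, and suppose that $v\to+\infty$ as $t\to\infty$. Then $\kappa\Delta v$ is a finite measure and $\Phi(v)\ge0$.
\end{Lemma}

\begin{proof}
For $\lambda\in\R$ the function $v_\lambda=\min(v,\lambda)$ is superharmonic, and $v_\lambda-\lambda$ vanishes near $D$. Since $\int_W\Delta\kappa=0$, we have
\[
\int_W\kappa\,(-\Delta v_\lambda)=-\int_W(v_\lambda-\lambda)\Delta\kappa=-\int_Wv_\lambda\,\Delta\kappa .
\]
As $\lambda\to\infty$, the positive measures $-\Delta v_\lambda$ converge weakly to $-\Delta v$. Therefore
$\int_W\kappa(-\Delta v)\le-\int_Wv\,\Delta\kappa<\infty$.
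\end{proof}

\subsection{Mass and volume}

The next lemma is where $n\ge2$ is needed. Its proof adapts Demailly's derivation~\cite{De93} of the Hodge type inequalities from Yau's solution of the Calabi conjecture.

\begin{Lemma}\label{lem:vol}
If $\omega$ has finite mass, then $\int_W\omega^n<\infty$.
\end{Lemma}

\begin{proof}
By the Skoda--El Mir theorem~\cite[Chapter III, \S2]{DeB}, a closed positive current with locally finite mass near an analytic set extends by zero to a closed current. So $\omega^{n-1}$ is a closed current on $\{t>T\}\cup D$.

Let $K\subset\{\kappa=1\}\backslash D$ be a compact set with $V=\int_K\omega^n>0$, and let $a>1$. Choose a smooth volume form $\mu$ on $M$ with $\mu\ge\omega^n$ on $K$ and $\int_M\mu=aV$. By~\cite{Y78} there is a K\"ahler form $\omega'=\omega_M+\ddb\psi$ on $M$ with
\[
\omega'^n=c\mu,\qquad c=\frac1{aV}\int_M\omega_M^n,\qquad\sup_M\psi=0 .
\]
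The inequality between arithmetic and geometric means gives $\omega'\wedge\omega^{n-1}\ge c^{1/n}\omega^n$ on $K$. Integrating by parts against the closed current $\omega^{n-1}$, we obtain
\begin{equation}\label{eq:KT}
\Big(\frac1a\int_M\omega_M^n\Big)^{\frac1n}V^{\frac{n-1}n}\le\int\kappa\,\omega'\wedge\omega^{n-1}
=\int\kappa\,\omega_M\wedge\omega^{n-1}+\int\psi\,\ddb\kappa\wedge\omega^{n-1}.
\end{equation}
Here $\ddb\kappa\wedge\omega^{n-1}$ is a fixed smooth form on $M$, and the $\omega_M$-plurisubharmonic functions with supremum zero are bounded in $L^1(M)$. So the right-hand side is bounded independently of $K$, and hence so is $V$.
\end{proof}

\section{Computations for the scalar curvature}\label{s:obs}

\subsection{Ends of general type}

Let $b_j$ be real numbers. A Hermitian metric on $K_M+\sum b_jD_j$ near $D$ amounts to a volume form
\begin{equation}\label{eq:nu}
\nu=e^{\psi+\sum b_jt_j}\,\omega_M^n ,
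\end{equation}
where $\psi$ is a function on a neighborhood of $D$ in $M$. We allow $\psi$ to be quasi-plurisubharmonic, so that it is always bounded above on $W$. We call $\nu$ \emph{regular} if $\psi$ is smooth. The $b_j$ are the \emph{exponents} of $\nu$, and the curvature of the Hermitian metric is the current
\[
\Theta(\nu)=\ddb\psi+\sum b_j\,\ddb t_j-\rho(\omega_M).
\]
If all exponents are less than one then $\int_W\nu<\infty$, and for regular $\nu$ the converse is also true. On $W$ we have the basic identity
\begin{equation}\label{eq:G}
\Delta G=s+\tr\Theta(\nu),\qquad\text{where}\quad G=\log\frac{\nu}{\omega^n}.
\end{equation}

\begin{Definition}\label{def:gt}
The end along $D$ is \emph{of general type} if there is a volume form~\eqref{eq:nu}, with all exponents less than one, such that $\Theta(\nu)\ge c\,\omega_M$ near $D$ for some $c>0$.
\end{Definition}

For example, this holds if $K_M+D$ is big, since the class of $K_M+(1-\varepsilon)D$ then contains a K\"ahler current on $M$ for small $\varepsilon>0$.

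\begin{proof}[Proof of Theorem~\ref{thm:fin}]
Take $\nu$ as in Definition~\ref{def:gt}, and choose $\delta>0$ so small that $b_j+\delta<1$ for all $j$ and $\Theta(\nu)+\delta\,\ddb t\ge0$. Let $u$ be the function given by Lemma~\ref{lem:pot} for $f=s_-$. By~\eqref{eq:G},
\[
\Delta(G+\delta t-u)=s_++\tr\big(\Theta(\nu)+\delta\,\ddb t\big)\ge0 .
\]
Since $u\ge0$, we also have $\int_We^{G+\delta t-u}\omega^n\le\int_We^{\delta t}\nu<\infty$. So Lemma~\ref{lem:max} gives $G+\delta t-u\le C$. The function $v=u-G$ therefore satisfies
\[
v\ge\delta t-C,\qquad-\Delta v=s_++\tr\Theta(\nu)\ge s_++c\tr\omega_M .
\]
By Lemma~\ref{lem:flux}, both $s_+$ and $\tr\omega_M$ are integrable on $W$. The latter means that $\omega$ has finite mass, and Lemma~\ref{lem:vol} shows that its volume is finite.
\end{proof}

\subsection{Non-existence of metrics with non-negative scalar curvature}

\begin{Proposition}\label{prop:no}
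Suppose that there are regular volume forms $\nu_0$ and $\nu_1$ such that
\begin{itemize}\itemsep=0pt
\item[$(a)$] $\Theta(\nu_0)>0$ near $D$, and all exponents of $\nu_0$ are less than one,
\item[$(b)$] $\Theta(\nu_1)\ge0$ near $D$, and some exponent of $\nu_1$ is at least one.
\end{itemize}
Then no K\"ahler metric which is complete along $D$ has $s\ge0$ near $D$.
\end{Proposition}

\begin{proof}
Suppose that $\omega$ is such a metric. By (a) and Theorem~\ref{thm:fin}, $W$ has finite volume.

For $0\le\lambda\le1$ put $\nu_\lambda=\nu_0^{1-\lambda}\nu_1^\lambda$ and $G_\lambda=\log(\nu_\lambda/\omega^n)$. By~\eqref{eq:G} each $G_\lambda$ is subharmonic on $W$, and on $\partial W$ we have $G_\lambda\le C$ with $C$ independent of $\lambda$. Let $\lambda_*\in(0,1]$ be the first value at which some exponent of $\nu_\lambda$ equals one. For $\lambda<\lambda_*$ the form $\nu_\lambda$ is integrable, so Lemma~\ref{lem:max} gives $G_\lambda\le C$ on all of $W$. Letting $\lambda\to\lambda_*$, we get $\omega^n\ge e^{-C}\nu_{\lambda_*}$. But $\int_W\nu_{\lambda_*}=\infty$, which is a contradiction.
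\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:no}]
In case (i) there is a regular $\nu_1$ with all exponents equal to one and $\Theta(\nu_1)>0$ near $D$. Proposition~\ref{prop:no} applies with $\nu_0=e^{-\varepsilon t}\nu_1$ for small $\varepsilon>0$.

Let us check that (i) holds when $D$ is smooth and $K_D=(K_M+D)|_D$ is ample. Extend a positively curved metric of $K_D$ to a neighborhood of $D$, and multiply it by $\exp(-A|\sigma|^2)$, where $\sigma$ defines $D$. At points of $D$ this adds $A\,i\nabla\sigma\wedge\overline{\nabla\sigma}$ to the curvature. So for large $A$ the curvature is positive on $TM|_D$, and hence near $D$.

In case (ii), write the pull-back of the canonical divisor of the germ as $K_M+\sum b_jD_j$. A multiple of it is trivial near $D$, so there is a regular $\nu_1$ with exponents $b_j$ and $\Theta(\nu_1)=0$. Since the singularity is not log terminal, some $b_j$ is at least one. As the resolution is obtained by blow-ups, there are integers $a_j>0$ such that $-\sum a_jD_j$ is relatively ample, and this divisor has a metric of positive curvature near $D$. For large $m$ we thus obtain a form $\nu_0$ with exponents $b_j-ma_j$ which satisfies (a).
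\end{proof}

\begin{Remark}\label{rem:top}
Let $B\subset\CP^4$ be a smooth sextic. It is simply connected and not spin, so it has a Riemannian metric of positive scalar curvature~\cite{GL}. Hence $B\times\C$ has a complete Riemannian metric of uniformly positive scalar curvature. By Theorem~\ref{thm:no} it has no complete K\"ahler metric with $s\ge0$, even outside a compact set.
\end{Remark}

\subsection{The total scalar curvature}

\begin{proof}[Proof of Theorem~\ref{thm:CV}]
Take $\nu=e^t\omega_M^n$. Then $\Theta=\Theta(\nu)$ is a smooth form on $M$ in the class $2\pi c_1(K_M+D)$, and~\eqref{eq:G} holds on all of $M\backslash D$. Since the mass is finite, $\tr\omega_M$, $\tr\Theta$ and $\Delta t$ are integrable. Choose $A>0$ with $\Theta-\varepsilon\,\ddb t\ge-A\omega_M$ for all $\varepsilon\in[0,2]$, and let $u$ be given by Lemma~\ref{lem:pot} for $f=s_-+A\tr\omega_M$.

Let $0<\varepsilon\le1$. The function $G-\varepsilon t-u$ is subharmonic on $W$ and its exponential is integrable, so it is bounded above by Lemma~\ref{lem:max}. Thus the superharmonic function $u-G+2\varepsilon t$ tends to $+\infty$ along $D$. By Lemma~\ref{lem:flux} its Laplacian is integrable, and hence so is $s$. The same lemma gives
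\[
\Phi(G)\le\Phi(u)+2\varepsilon\,\Phi(t)\le2\varepsilon\,\Phi(t).
\]
Letting $\varepsilon\to0$ we obtain $\Phi(G)\le0$. Finally, $1-\kappa$ has compact support in $M\backslash D$, so that
\[
\Phi(G)=\int_{M\backslash D}\Delta G\;\omega^n=\int_{M\backslash D}s\,\omega^n+n\int_{M\backslash D}\Theta\wedge\omega^{n-1}.
\]
This proves the inequality.
\end{proof}

\begin{Corollary}
Suppose that $K_M+D$ is ample. Then every complete K\"ahler metric on $M\backslash D$ with $s_-$ integrable has finite volume, and
\[
\int s\,\omega^n\le-2\pi n\,\big((K_M+D)^n\big)^{\frac1n}\Big(\int\omega^n\Big)^{\frac{n-1}n}.
\]
\end{Corollary}

\begin{proof}
By Theorem~\ref{thm:fin} the volume and the mass are finite, so Theorem~\ref{thm:CV} applies. To estimate its right-hand side, take $\omega_M\in c_1(K_M+D)$, use~\eqref{eq:KT} with $\kappa$ replaced by $1$, and let $a\to1$.
\end{proof}

The complete K\"ahler--Einstein metric of~\cite{Ko} gives equality, both here and in Theorem~\ref{thm:CV}.

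\section{Computations for affine bundles over elliptic curves}\label{s:ell}

Let $E$ be an elliptic curve and $L\to E$ a line bundle of negative degree. As in~\cite{Hon}, we use the fact that rescaling the fibers turns any affine bundle with linear part $L$ into a small deformation of $L$. We shall deform the SFK metric on $L$ found by Hwang--Singer~\cite{HS}. Its end is collapsed, so the twistor compactification used in~\cite{Hon} is not available, and we solve the equation directly. The linearized equation has two obstructions in spaces of decaying functions. We remove them by letting the geometry at infinity vary in a two-parameter family.

\subsection{Some generalities on the model metrics}

Choose a Hermitian metric on $L$ such that the function $t=\log|\zeta|^2$, $\zeta\in L$, satisfies $\ddb t=\eta$ off the zero section, where $\eta$ is the pull-back of a flat K\"ahler form on $E$. Functions of $|\zeta|$ are called \emph{radial}. Fix a smooth function $\chi(x)$ with $\chi=0$ for $x\le2$ and $\chi=1$ for $x\ge3$. For small $p=(p_1,p_2)\in\R^2$ put
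\[
F_p(x)=x-1+\chi(x)(p_1+p_2x),\qquad\varphi_p(x)=F_p(x)/x\qquad(x\ge1).
\]
We define radial functions $x_p:L\to[1,\infty)$ and $f_p:L\to\R$ by
\[
\frac{dx_p}{dt}=\varphi_p(x_p),\qquad\frac{df_p}{dt}=x_p-1,
\]
normalized so that $(x_p-1)e^{x_p}=|\zeta|^2$ and $f_p=x_p^2/2$ where $x_p\le2$. These formulas show that both functions are smooth on $L$, and that
\[
\omega_p=\eta+\ddb f_p=x_p\,\eta+\varphi_p(x_p)\,i\partial t\wedge\bar\partial t
\]
is a K\"ahler form on $L$. Up to a constant factor, $x_p$ is the moment map of the rotation of the fibers. When $p$ is fixed we write $x$, $F$, $\varphi$ for $x_p$, $F_p(x_p)$, $\varphi_p(x_p)$, and a prime means $d/dx$.

We have $\omega_p^2=2F\,\eta\wedge i\partial t\wedge\bar\partial t$. In local coordinates $(z,\zeta)$, with $z$ flat on $E$, this is a constant multiple of $F\,|dz\wedge d\zeta/\zeta|^2$. Hence $\rho=-\ddb\log F$, and for radial $u$,
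\begin{equation}\label{eq:rad}
\Delta u=\frac{(Fu')'}{x},\qquad s(\omega_p)=-\frac{F''}{x}.
\end{equation}
So $\omega_0$ is scalar-flat; it is the Hwang--Singer metric. In general $s(\omega_p)$ has compact support.

Let $Y$ be the unit circle bundle of $L$ and $\theta$ its connection form. Off the zero section, $L=(1,\infty)\times Y$. Up to constant factors in each term, the metric and its volume form are
\begin{equation}\label{eq:g}
\varphi^{-1}dx^2+\varphi\,\theta^2+x\,|dz|^2,\qquad x\,dx\wedge\theta\wedge\eta .
\end{equation}
In the obvious orthonormal coframe, the structure functions depend only on $x$, and their $k$-th derivatives are $O(x^{-1-k})$. Thus the curvature is $O(x^{-2})$, and all its covariant derivatives are bounded. Also, $\omega_p$ is complete, $x$ is comparable at infinity to the distance from a fixed point, the volume growth is quadratic, and the volumes of unit balls are bounded below. So $\omega_p$ has bounded geometry. The differential equation for $x_p$ shows that $x_p/x_0=1+O(|p|)$, and that $\omega_p-\omega_0$ and each of its covariant derivatives are $O(|p|)$, uniformly on $L$. All constants below are independent of small $p$.

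We write $\|\cdot\|$ for the $L^2$ norm of $\omega_p$. Let $H^k_N$ be the space of real functions (or tensors) $u$ such that $x_0^Nu$ lies in the $L^2$ Sobolev space $H^k(L,\omega_0)$. Since the real dimension is four, functions in $H^3_0$ are bounded, and multiplication $H^3_N\times H^3_{N'}\to H^3_{N+N'}$ is continuous.

\subsection{The linearized equation}

Let $\cD_pu=\bar\partial\nabla^{1,0}u$, and let $P_p$ be the symmetric operator on real functions associated with the quadratic form $\|\cD_pu\|^2$. We recall (see~\cite[Chapter 4]{Sz}) that
\[
P_pu=\Delta^2u+\langle\rho,\ddb u\rangle+\re\langle\partial s,\partial u\rangle ,
\]
and that the derivative of the scalar curvature at $\omega_p$ in the direction $\ddb u$ is
\begin{equation}\label{eq:lin}
-P_pu+\re\langle\partial s(\omega_p),\partial u\rangle .
\end{equation}
For compactly supported $u$, Bochner's formula and the decay of the curvature give
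\begin{equation}\label{eq:Boch}
\|\Delta u\|^2\le\|\cD_pu\|^2+C\|x^{-1}\nabla u\|^2 .
\end{equation}
Since $\nabla^{1,0}x$ is holomorphic and $|\partial x|^2=\varphi$, radial functions satisfy
\begin{equation}\label{eq:Drad}
\langle\cD_pu,\cD_pv\rangle=\varphi^2u''v'' .
\end{equation}

Let $\Pi$ denote averaging over the level sets of $|\zeta|$ with respect to $\theta\wedge\eta$. By~\eqref{eq:g} it is the orthogonal projection onto radial functions, and it commutes with multiplication by them. If $u$ is smooth, then $\Pi u$ is a smooth even function of $|\zeta|$, and so a smooth function of $x\in[1,\infty)$. The operator $P_p$ is symmetric and preserves radial functions, so it commutes with $\Pi$.

\begin{Lemma}\label{lem:ker}
Every real solution of $\cD_pu=0$ on $L$ has the form $c_1x+c_2$.
\end{Lemma}

\begin{proof}
The field $\nabla^{1,0}u$ is holomorphic and $J\nabla u$ is a Killing field. Along the zero section $E$, the normal component of $\nabla^{1,0}u$ is a holomorphic section of $L$, so it vanishes. What remains is a holomorphic vector field on $E$ with a zero at the maximum of $u|_E$, so it vanishes too. Thus $J\nabla u$ is zero along $E$, and its derivative at a point of $E$ is an infinitesimal rotation of the normal plane. A Killing field is determined by its $1$-jet at one point, so $J\nabla u=c_1J\nabla x$.
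\end{proof}

\begin{Lemma}\label{lem:coer}
If $p$ is small, then every real $u\in C_c^\infty(L)$ with $\Pi u=0$ satisfies
\[
N(u):=\|x^{-1}u\|+\|x^{-1/2}\nabla u\|\le C\|\cD_pu\| .
\]
\end{Lemma}

\begin{proof}
By~\eqref{eq:g}, the metric on a level set of $x$ is at most $Cx$ times a fixed metric on $Y$. The Poincar\'e inequality on $Y$ therefore gives $\|x^{-1}u\|\le C\|x^{-1/2}\nabla u\|$. On the other hand
\[
\int x^{-1}|\partial u|^2=-\int x^{-1}u\,\Delta u+\frac12\int u^2\Delta(x^{-1}),
\]
and $\Delta(x^{-1})=O(x^{-3})$ by~\eqref{eq:rad}. Hence $N(u)^2\le C\|\Delta u\|^2+C\|x^{-3/2}u\|^2$. We combine this with~\eqref{eq:Boch}. Outside a large fixed compact set $K$, the error terms are absorbed by $N(u)^2$, and we obtain
\[
N(u)^2+\|\Delta u\|^2\le C\|\cD_pu\|^2+C\|u\|^2_{H^1(K)} .
\]

If the lemma were false, there would be $p^{(j)}\to0$ and $u_j$ with $\Pi u_j=0$, $N(u_j)=1$ and $\|\cD_{p^{(j)}}u_j\|\to0$. By the last inequality, $u_j$ is bounded in $H^2_{\rm loc}$ and bounded away from zero in $H^1(K)$. A subsequence converges in $H^1_{\rm loc}$ to a function $u\neq0$ with $\cD_0u=0$ and $\Pi u=0$. This contradicts Lemma~\ref{lem:ker}.
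\end{proof}

\begin{Proposition}\label{prop:lin}
Let $p$ be small, and let $f\in H^3_{10}$ satisfy
\begin{equation}\label{eq:mom}
\int_Lf\,\omega_p^2=\int_Lx_pf\,\omega_p^2=0 .
\end{equation}
Then there is a unique $u\in H^7_5$ with $P_pu=f$, and $\|u\|_{H^7_5}\le C\|f\|_{H^3_{10}}$.
\end{Proposition}

\begin{proof}
If $u\in H^7_5$ and $P_pu=0$, then $\cD_pu=0$ by integration by parts, and $u=0$ by Lemma~\ref{lem:ker}. This is the uniqueness.

For the existence, assume $\|f\|_{H^3_{10}}=1$. It suffices to find a distributional solution with $\|x^5u\|\le C$, because interior elliptic estimates on balls of a fixed radius then give the bound in $H^7_5$. We treat $f_1=f-\Pi f$ and $f_2=\Pi f$ separately.

Let $\mathcal H$ be the completion of $\{v\in C_c^\infty\mid\Pi v=0\}$ in the norm $\|\cD_pv\|$. By Lemma~\ref{lem:coer} it is a space of functions on which $N(v)\le C\|\cD_pv\|$. Put $w=(R+x)^6$ with $R\ge1$. Using~\eqref{eq:Drad}, we find
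\[
w^{-1}|\nabla w|\le CR^{-1/2}x^{-1/2},\qquad w^{\mp1}|\cD_pw^{\pm1}|\le CR^{-1}x^{-1}.
\]
Consequently
\[
\|w^{\mp1}\cD_p(w^{\pm1}v)-\cD_pv\|\le CR^{-1/2}\|\cD_pv\| .
\]
We fix $R$ so large that the bilinear form $\re\int\langle\cD_p(w^{-1}v),\cD_p(w\tilde v)\rangle$ is coercive on $\mathcal H$. The functional $\tilde v\mapsto\int f_1w\tilde v$ has norm at most $C\|xwf_1\|\le C$. By the Lax--Milgram lemma it is represented by some $v\in\mathcal H$, and $u_1=w^{-1}v$ satisfies $\|x^5u_1\|\le\|x^{-1}v\|\le C$. The equation $P_pu_1=f_1$ holds against test functions annihilated by $\Pi$. Against radial test functions both of its sides vanish. So it holds on $L$.

Next we regard $f_2$ as a bounded function of $x$, and put
\[
h(x)=\int_x^\infty(y-x)f_2(y)\,y\,dy=\int_1^x(x-y)f_2(y)\,y\,dy .
\]
The two integrals agree by~\eqref{eq:mom}. The first gives $|h|\le Cx^{-8}$, because $\int y^{21}f_2^2\,dy\le C$. The second gives $|h|\le C(x-1)^2$ near $x=1$. Therefore $|h/(x\varphi^2)|\le Cx^{-9}$ on $(1,\infty)$. Integrating twice from infinity, we get a $C^{1,1}$ function $u_2(x)$ with
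\[
x\varphi^2u_2''=h,\qquad|u_2|\le Cx^{-7}.
\]
In particular $\|x^5u_2\|\le C$. Since $h(1)=h'(1)=0$, a radial test function $\xi$ satisfies
\[
\int_1^\infty\varphi^2u_2''\xi''\,x\,dx=\int_1^\infty h''\xi\,dx=\int_1^\infty f_2\,\xi\,x\,dx .
\]
By~\eqref{eq:Drad}, this says that $P_pu_2=f_2$ against radial test functions. Against test functions annihilated by $\Pi$ both sides vanish. Thus $u=u_1+u_2$ is the required solution.
\end{proof}

\subsection{Deformations of the Hwang--Singer metric}

\begin{Theorem}\label{thm:ell}
Every affine $\C$-bundle of negative degree over an elliptic curve admits a complete SFK metric with quadratic volume growth, quadratic curvature decay and square-integrable curvature.
\end{Theorem}

\begin{proof}
Let $A\to E$ have linear part $L$. A smooth section of $A$ identifies $A$ with $L$ as a smooth bundle. In a local holomorphic trivialization $(z,\zeta)$ of $L$, holomorphic coordinates of $A$ are then of the form $(z,\zeta+a(z))$ with $a$ smooth, and the local forms $\bar\partial a$ define a global $L$-valued $(0,1)$-form $\beta$ on $E$.

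For $\varepsilon\ge0$ let $J_\varepsilon$ be the complex structure on $L$ with holomorphic coordinates $(z,\zeta+\varepsilon a(z))$. If $\varepsilon>0$, multiplication by $\varepsilon$ is a biholomorphism from $A$ to $(L,J_\varepsilon)$. So it is enough to construct the metric for one small $\varepsilon>0$. We have $J_\varepsilon=J_0+\varepsilon B$, where $B$ is the sum of $2i\beta\otimes\partial_\zeta$ and its conjugate. The field $\zeta\partial_\zeta$ has bounded length, so $B$ and all its covariant derivatives are $O(|\zeta|^{-1})$. This decays faster than any power of $x_0$.

For $u\in H^7_5$ consider the form
\[
\omega_{\varepsilon,p,u}=\eta+i\partial_\varepsilon\bar\partial_\varepsilon(f_p+u),
\]
where the operators are those of $J_\varepsilon$. It is closed, and it has type $(1,1)$ for $J_\varepsilon$ because the projection to $E$ is $J_\varepsilon$-holomorphic. The derivatives of $f_p$ grow at most polynomially. So the associated symmetric tensor differs from that of $(J_0,\omega_p+\ddb u)$ by $O(\varepsilon)$ in $H^5_{10}$. When $\varepsilon$, $p$ and $u$ are small, it is therefore a K\"ahler metric uniformly equivalent to $\omega_0$. Define $\mathcal R=\mathcal R(\varepsilon,p,u)$ by
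\begin{equation}\label{eq:R}
s(\omega_{\varepsilon,p,u})=s(\omega_p)-P_pu+\mathcal R .
\end{equation}
The scalar curvature is a smooth function of the $2$-jet of the metric. Taylor's formula, \eqref{eq:lin} and the multiplication $H^3_5\times H^3_5\to H^3_{10}$ give
\begin{equation}\label{eq:Rest}
\|\mathcal R\|_{H^3_{10}}\le C\big(\varepsilon+|p|\,\|u\|_{H^7_5}+\|u\|_{H^7_5}^2\big).
\end{equation}
The middle term accounts for $\re\langle\partial s(\omega_p),\partial u\rangle$, which is supported in a fixed compact set.

For $q\in\R^2$ we introduce the compactly supported function
\[
S_p(q)=-x^{-1}\big(\chi(x)(q_1+q_2x)\big)'',\qquad x=x_p .
\]
Then $S_p(p)=s(\omega_p)$ by~\eqref{eq:rad}, and integration by parts gives
\[
\int_1^\infty S_p(q)\,x\,dx=-q_2,\qquad\int_1^\infty S_p(q)\,x^2\,dx=q_1 .
\]
Hence for given $(p,u)$ there is a unique $q$ such that $S_p(q)+\mathcal R$ satisfies~\eqref{eq:mom}, and $|q|\le C\|\mathcal R\|_{H^3_{10}}$. Let $v\in H^7_5$ be the solution of
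\begin{equation}\label{eq:fix}
P_pv=S_p(q)+\mathcal R(\varepsilon,p,u)
\end{equation}
given by Proposition~\ref{prop:lin}, and put $\mathcal T(p,u)=(q,v)$. On the ball
\[
\mathcal B=\{(p,u)\in\R^2\times H^7_5\mid|p|+\|u\|_{H^7_5}\le\delta\},
\]
the estimate~\eqref{eq:Rest} gives $|q|+\|v\|_{H^7_5}\le C(\varepsilon+\delta^2)$. So $\mathcal T$ maps $\mathcal B$ to itself if $\delta$ is small and $\varepsilon=\delta^2$.

In the weak topology the convex set $\mathcal B$ is compact and metrizable. We claim that $\mathcal T$ is continuous for this topology. Along a weakly convergent sequence in $\mathcal B$, the parameters $p$ converge and the functions $u$ converge in $C^4_{\rm loc}$. So the functions $\mathcal R$ converge locally uniformly. As they are bounded in $H^3_{10}$, the integrals which determine $q$ converge as well. The functions $v$ are bounded in $H^7_5$, and each of their weak limit points solves the limit of~\eqref{eq:fix}. The claim now follows from the uniqueness in Proposition~\ref{prop:lin}.

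By the Schauder--Tychonoff theorem $\mathcal T$ has a fixed point $(p,u)$. Comparing~\eqref{eq:fix} with~\eqref{eq:R}, we see that $s(\omega_{\varepsilon,p,u})=0$. Since $u\in C^{4,\alpha}_{\rm loc}$, elliptic regularity shows that it is smooth. The metric is uniformly equivalent to $\omega_0$, so it is complete and has quadratic volume growth. Its $2$-jet differs from that of $\omega_p$ by $O(x^{-5})$. So its curvature is $O(x^{-2})$, which is square-integrable against $x\,dx$.
\end{proof}

The canonical bundle of $A$ is the pull-back of $L^{-1}$. Thus $c_1(A)\ne0$ in real cohomology, and $A$ has no Ricci-flat K\"ahler metric.

\subsection{Classification}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
An affine bundle $A$ with linear part $L$ is the complement of a section $D$ in a ruled surface, and the normal bundle of $D$ is $L^{-1}$. If $g\ge2$, then $K_D$ is ample, and $A$ has no complete SFK metric by Theorem~\ref{thm:no}\,(i).

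Let $g=1$. If $\deg L>0$, then $D$ contracts to a simple elliptic singularity. This is Gorenstein and not log terminal, so Theorem~\ref{thm:no}\,(ii) excludes a complete SFK metric. If $\deg L<0$, the metric is given by Theorem~\ref{thm:ell}.

Finally let $\deg L=0$, and recall that $A$ is determined by a class in $H^1(E,L)$. If $L$ is non-trivial this group vanishes, and $A=L$ is a flat unitary bundle. If $L$ is trivial and $E=\C/\Lambda$, then $A$ is the quotient of $\C^2$ by the translations $(\lambda,c\bar\lambda)$, $\lambda\in\Lambda$, for some $c\in\C$. In both cases $A$ has a complete flat K\"ahler metric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g$ be the genus of $C$. If $g\ge2$, there is no complete SFK metric by Theorem~\ref{thm:no}\,(i). So let $g\le1$, which means $(K_M+C)\cdot C\le0$. The list of such pairs is classical, and we recall how it is obtained.

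Suppose first that $K_M+C$ is nef. Then $(K_M+C)\cdot C=0$, and $K_M+C$ is numerically trivial by the Hodge index theorem. So $M$ is a del Pezzo surface and $C\in|-K_M|$. In this case $M\backslash C$ has a complete Ricci-flat K\"ahler metric by~\cite{TY}.

Otherwise, the cone theorem gives an extremal rational curve $\ell$ with $-K_M\cdot\ell>C\cdot\ell\ge1$. By the classification of extremal rays on surfaces~\cite[Theorem 1.28]{KM}, $\ell$ is either a line in $\CP^2$ or a fiber of a $\CP^1$-bundle.

If $M=\CP^2$, then $C$ is a line or a conic. The complement of a line is $\C^2$. The complement of a conic is the quotient of the affine quadric $z_1^2+z_2^2+z_3^2=1$ by the free involution $z\mapsto-z$, which preserves the Eguchi--Hanson metric.

If $M$ is a $\CP^1$-bundle with fiber $\ell$, then $C\cdot\ell=1$. So $C$ is a section, and $M\backslash C$ is an affine $\C$-bundle of degree $-C^2<0$ over a curve of genus $g$. It has a complete SFK metric by~\cite[Corollary 1.3]{Hon} when $g=0$, and by Theorem~\ref{thm:ell} when $g=1$.
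\end{proof}

\end{document}
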